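\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\an}{\mathrm{an}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}

\title[Relative skeleta and compatible deformations]{Relative skeleta and
compatible deformations in non-Archimedean geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Hrushovski and Loeser, the Berkovich space of a
quasi-projective variety deformation retracts onto a skeleton. We prove that
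skeleta and retractions can be chosen to vary continuously in every family
that is smooth away from finitely many points of each fibre. The base is
arbitrary and is neither stratified nor modified. There is no restriction on
the dimensions or on the residue characteristic. The same holds for
quasi-smooth morphisms of compact good strictly analytic spaces. For these
algebraic families we deduce the existence of compatible deformation
retractions of source and target, a problem studied by Welliaveetil. The
universal plane cubic shows that flatness alone does not give continuously
varying skeleta.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The homotopy type of a Berkovich space is usually described by a skeleton, a
finite complex onto which the space retracts. Berkovich constructed skeleta of
curves \cite{Ber90} and of spaces with a polystable model \cite{Ber99}.
Hrushovski and Loeser \cite{HL} constructed them for all quasi-projective
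varieties, using model theory in place of semistable reduction.

Much less is known about morphisms. Ehresmann's theorem has no literal
analogue, since an elliptic curve is contractible or has the homotopy type of a
circle according to the size of its $j$-invariant. One can still ask that the
skeleta of the fibres vary continuously. The uniform version of the theorem of
Hrushovski and Loeser \cite[\S 11.7]{HL} makes them vary definably, but allows
them to jump. Welliaveetil proposed a closely related problem
\cite[Statement 1]{Wel}.

\begin{problem}
Given a flat surjective morphism $\phi\colon V'\to V$ of quasi-projective
varieties, find deformation retractions $H'$ of $V'^{\an}$ and $H$ of $V^{\an}$
onto finite complexes such that $\phi^{\an}\circ H'_t=H_t\circ\phi^{\an}$ for
all $t$.
\end{problem}

He solved it over a dense open subset of $V$, and for families of curves over a
smooth curve. In this article we answer both questions, over the whole base and
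in every dimension, for morphisms with isolated singularities.

Throughout, $K$ is an algebraically closed field, complete for a non-trivial
non-Archimedean absolute value. Deformation retractions are strong and are
parametrized by $[0,1]$. A space is \emph{polyhedral} if it is homeomorphic to
a real semialgebraic set, or equivalently to a union of open simplices of a
finite simplicial complex. A compact polyhedral space is homeomorphic to a
finite simplicial complex.

\subsection{Relative skeleta exist over the whole base}

\begin{defi}
A \emph{relative skeleton} of a morphism $f\colon X\to Y$ of Hausdorff analytic
spaces is the image $S$ of a deformation retraction $H$ of $X$ such that
$f\circ H_t=f$ for all $t$, and $S_y=S\cap f^{-1}(y)$ is polyhedral for every
$y\in Y$.
\end{defi}

Thus $S$ is closed, and $H$ retracts all the fibres onto skeleta at once,
including the fibres over non-rigid points. A morphism of varieties has
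\emph{isolated singularities} if its non-smooth locus is quasi-finite over the
target.

\begin{thm}\label{main}
Let $f\colon X\to Y$ be one of the following.
\begin{enumerate}[(A)]
\item The analytification of a morphism of quasi-projective $K$-varieties with
isolated singularities.
\item A quasi-smooth morphism of compact Hausdorff good strictly $K$-analytic
spaces.
\end{enumerate}
Then $f$ has a relative skeleton. The deformation retraction can be chosen to
commute with base change, and to preserve finitely many given tame functions
$X\to\R_{>0}$.
\end{thm}

Here a continuous function $X\to\R_{>0}$ is \emph{tame} if, in case (A), it is
definable, and if, in case (B), $X$ is a finite union of strictly affinoid
domains on each of which it equals $|h|^q$ with $h$ invertible and
$q\in\mathbb Q$. \emph{Commuting with base change} means that we construct a
deformation retraction of $X\times_YY'$ for every good Hausdorff space
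$Y'\to Y$ over a complete extension of $K$, and that these are intertwined by
all morphisms $Y''\to Y'$ over $Y$.

In case (A) the morphism need not be flat or proper, and the base may be
singular. Examples are all smooth morphisms of quasi-projective varieties, flat
families of reduced curves, and the universal family of projective
hypersurfaces with isolated singularities. Case (B) includes every smooth
proper morphism to a strictly affinoid space, algebraic or not. The conclusion
is false for flat morphisms, even between smooth projective varieties
(Proposition \ref{cubic}).

\subsection{Compatible deformations}

\begin{thm}\label{compatible}
Let $\phi\colon V'\to V$ be a morphism of quasi-projective $K$-varieties with
isolated singularities. There are deformation retractions $H'$ of $V'^{\an}$
and $H$ of $V^{\an}$, with polyhedral images, such that
$\phi^{\an}\circ H'_t=H_t\circ\phi^{\an}$ for all $t$. If $V'$ and $V$ are
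projective, both images are homeomorphic to finite simplicial complexes.
\end{thm}

For non-proper varieties the images may be non-compact, as are the skeleta of
\cite[Theorem 11.1.1]{HL} and \cite[Theorem 1.1]{Wel}. This cannot be avoided
(Remark \ref{noncompact}). We do not treat the Problem for flat morphisms with
non-isolated singularities.

\subsubsection*{Sketch of the proofs}
The construction in \cite{HL} retracts one coordinate at a time, stopping at
the convex hull of a divisor. It loses continuity where the divisor contains a
whole fibre, and in a family this forces one to shrink the base at each step.

We run such an induction on \emph{boxes}, that is, closed polydiscs of positive
radii, rather than on points. The generic point of a box lies on no divisor. So
the stopping time can be evaluated there, by means of Gauss norms, and it is
then continuous everywhere. In this way a statement about the generic fibre
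(\S\ref{tools}) yields a retraction over the entire base (\S\ref{boxes}).

To reach this setting, we inflate each point of a smooth family to a small
polydisc in its fibre. We embed the resulting space in a space of boxes by
listing the coordinates of all charts (\S\ref{relative}). A chart is switched
off by increasing its radius until its box no longer depends on the point. The
final homotopy preserves the distance to the singular locus, and therefore
extends across isolated singularities. For Theorem \ref{compatible} we lift a
suitable deformation of the base to the relative skeleton.

\subsection{Related work}
The closest earlier results are in \cite{Wel}. Proposition 5.2 there gives a
fibrewise homotopy over a dense open subset of the base, and \S\S 6--7 treat
one-dimensional bases and locally trivial morphisms. Those results allow
non-isolated singularities, so ours do not contain them. Berkovich's
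retractions \cite{Ber99} are compatible with polystable fibrations, when such
models exist. Connected components in analytic families are studied in
\cite{Poi}, and direct images of skeleta in \cite{DT}. The hypothesis in (A) is
the one under which Deligne showed that vanishing cycles behave well over a
base of any dimension; see \cite{Lau,Org}.

Inflation, and induction through fibrations in curves, come from
\cite{Ber90,Ber99,HL}. Lemma \ref{lifting} is a topological counterpart of
\cite[Lemma 10.1.1]{HL}. Lemma \ref{polyhedral} follows the treatment of Reeb
spaces in \cite{BCP}. Our embedding is modelled on Whitney's embedding of a
manifold by charts and cut-off functions.

\section{Berkovich spaces and the Hrushovski--Loeser theorems}

\subsection{Definable sets}
An \emph{extension} is a complete real valued field extending $K$. The letter
$L$ always denotes an extension that is algebraically closed, spherically
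complete and has value group $\R_{>0}$. Every extension embeds in such a field.
We often use that two points with the same image in an analytic space $Y$ lift,
for some $L$, to $L$-points with the same image in $Y(L)$.

Definability refers to the theory of algebraically closed valued fields, with
the value group written multiplicatively. A definable condition is evaluated at
a Berkovich point by lifting it to an $L$-point. This gives the definable
subsets of $V^{\an}\times\R_{>0}^\ell$, and the definable maps from them to
$\R_{\geq0}^k$. By quantifier elimination, a definable condition on
$(z,r)\in\A^n\times\R_{\geq 0}^\ell$ is a Boolean combination of monomial
inequalities in $r$ and finitely many $|P(z)|$, with $P$ polynomial. In
particular, a definable function of one real variable is piecewise monomial,
with finitely many pieces. We drop the superscript from $\A^{n,\an}$ and
$\PP^{n,\an}$.

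\subsection{Inflation in affine space}\label{inflation}
Let $Y$ be a good analytic space, $w\in\A^n_Y$ and $\lambda\in\R^n_{\geq0}$.
The \emph{inflation} $w_\lambda$ of $w$ is defined by
\[
|P(w_\lambda)|=\max_I|\partial^IP(w)|\,\lambda^I ,
\]
where the $\partial^I$ are the divided derivatives; cf.\ \cite[\S 6.1]{Ber90}.
It is the image of the Gauss point of the polydisc of polyradius $\lambda$
about any $L$-point above $w$. It is continuous in $(w,\lambda)$, it commutes
with coordinate projections and base change, and
$(w_\lambda)_{\lambda'}=w_{\max(\lambda,\lambda')}$.

Let $R\in F[t]$ be non-constant and $x\in\A^1_F$. Write $d_R(x)$ for the least
distance from an $L$-point above $x$ to a root of $R$. If $R(x)\neq0$, the
Newton polygon gives
\begin{equation}\label{distance}
d_R(x)=\min_{i\geq1}\bigl(|R(x)|/|\partial^iR(x)|\bigr)^{1/i}.
\end{equation}
We have $d_R(x_\rho)=\max(\rho,d_R(x))$. Every factor of $R$ has constant
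absolute value along the path $x_\rho$, $0\leq\rho\leq d_R(x)$.

\subsection{The results that we use}
We state three theorems of \cite{HL} for Berkovich spaces. The passage from
stable completions to Berkovich spaces is \cite[\S\S14.1--14.2]{HL}. All
homotopies start at the identity.

\begin{thm}[{\cite[11.1.1, 14.1.6 and \S 14.2]{HL}}]\label{HL1}
Let $V$ be a quasi-projective variety over an extension $F$, and let
$T\subset V^{\an}$ and $\xi\colon T\to\R^s_{\geq0}$ be definable. Let $G$ be a
finite group acting on $V$ and preserving $T$. There is a $G$-equivariant
deformation retraction of $T$ that preserves $\xi$. Its image is homeomorphic
to a semialgebraic set, on which $\xi$ is semialgebraic. If $F$ is
algebraically closed, this homeomorphism is the restriction of a continuous
definable map $\tau\colon T\to\R_{\geq0}^w$ preserved by the deformation.
\end{thm}

The next statement is the part of the uniform version that we need. The
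relation in it says that two points retract to the same point.

\begin{thm}[{\cite[11.7.1]{HL}}]\label{HL2}
Let $B$ be a $K$-variety and let $\xi$ be a definable map from $\PP^k\times B$
to $\R^s_{\geq0}$. There is a $K$-definable family of equivalence relations
$\sim_b$ on $\PP^k$ with the following properties.
\begin{enumerate}
\item For a point $b$ of $B$ in any valued field over $K$, the classes of
$\sim_b$ are the fibres of a $K(b)^{\mathrm{alg}}$-definable map from $\PP^k$
to a power of the value group with $0$ adjoined.
\item If $b$, $z$, $z'$ are $L$-points and $z\sim_bz'$, then $z$ and $z'$ are
joined by a path in $\PP^k_L$ on which $\xi(\cdot,b)$ is constant.
\end{enumerate}
\end{thm}

Call $a\in F^m$ \emph{generic} if its coordinates are algebraically independent
over $K$.

\begin{thm}[{\cite[\S7.4 and Lemma 11.3.2]{HL}}]\label{HL3}
Let $E$ be a finite separable extension of $K(a_1,\dots,a_m,t)$. There is a
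non-zero $R\in K[a,t]$, divisible by $t$, with the following property. Let $F$
be an extension and $a\in F^m$ generic. Let $C\to\PP^1_F$ be the base change of
the normalization of $\PP^1_{K(a)}$ in $E$. Then the standard homotopy of
$\PP^1_F$ with stopping divisor $\{R(a,\cdot)=0\}\cup\{\infty\}$ lifts to a
homotopy of $C^{\an}$.
\end{thm}

At time $r\in[0,1]$, this standard homotopy sends $x\in\A^1_F$ to $x_\rho$,
where
\begin{equation}\label{standard}
\rho=\min\bigl(r\max(1,|t(x)|)^2,\ d_{R(a,\cdot)}(x)\bigr).
\end{equation}

\section{Tools}\label{tools}

All spaces in this section are Hausdorff, and a component is a connected
component.

\subsection{Contractions}

\begin{defi}
A \emph{contraction along} a continuous map $\Phi\colon W\to M$ is a
deformation retraction of $W$ that preserves $\Phi$, and whose image meets each
fibre of $\Phi$ in a totally disconnected set.
\end{defi}

A contraction preserves each component of each fibre of $\Phi$ and retracts it
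to a connected set. So its image contains exactly one point of each such
component.

\begin{lem}\label{polyhedral}
Let $V$ be quasi-projective over an extension $F$, and let
$T\subset V^{\an}\times\R_{>0}^\ell$ be definable. Let
$M\subset\R^k_{\geq0}$ be locally closed, and let $\Phi\colon T\to M$ be
continuous, proper and definable. The image $S$ of any contraction along $\Phi$
is polyhedral.
\end{lem}

\begin{proof}
Let $\widetilde T\subset(V\times\Gm^\ell)^{\an}$ be the preimage of $T$. The
map $\widetilde T\to T$ is proper and surjective, with connected fibres. Its
composite with the retraction is therefore a proper surjection
$\widetilde T\to S$, whose fibres are the components of the fibres of $\Phi$ on
$\widetilde T$. By Theorem \ref{HL1}, $\widetilde T$ retracts onto a closed
subset $W$, which we identify with a semialgebraic set, by a deformation that
preserves $\Phi$. Hence $W\to S$ is a proper surjection whose fibres are the
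components of the fibres of the semialgebraic map $\Phi|_W$.

The corresponding equivalence relation on $W$ is closed and its projections to
$W$ are proper. It is semialgebraic by Hardt's triviality theorem. The quotient
by such a relation is a semialgebraic set, by \cite{Bru} or
\cite[Chapter 10, Theorem 2.15]{vdD}.
\end{proof}

Let $Z$ be a compact space with a continuous map to a compact interval. The
\emph{top} of a subset of $Z$ is its fibre over the right end point. We call
$Z$ \emph{rooted} if each of its components has a non-empty connected top.

\begin{lem}\label{lifting}
Let $(p,v)\colon W\to B\times M$ be a proper map of locally compact spaces. Let
$S\subset W$ be a closed subset containing exactly one point of each component
of each fibre of $(p,v)$. Let $\psi$ be a homotopy of $B$ such that, for all
$b\in B$, $c\in M$ and $s\in[0,1]$, the space
\[
Z(b,c,s)=\{(s',w)\in[0,s]\times W:\ p(w)=\psi_{s'}(b),\ v(w)=c\}
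\]
is rooted. Then $\psi$ lifts to a homotopy $h$ of $S$ that preserves $v$.
Moreover, $s\mapsto h_s(w)$ is the only path in $S$ that starts at $w$, lifts
$s\mapsto\psi_s(p(w))$ and keeps $v$ constant.
\end{lem}

\begin{proof}
For $w\in S$, let $C(s,w)$ be the component of $(0,w)$ in $Z(p(w),v(w),s)$. Its
top is a component of a fibre of $(p,v)$. Let $h_s(w)$ be the point of $S$ in
that top. The graph of a path is connected, so any path as in the statement
equals $s\mapsto h_s(w)$.

It remains to prove continuity. Let $(s_\alpha,w_\alpha)$ be a net converging
to $(s,w)$. By properness, the sets $C(s_\alpha,w_\alpha)$ eventually lie in a
fixed compact set. Every subnet therefore has a further subnet along which they
converge, in the Vietoris topology, to a compact connected set $C$, and along
which $h_{s_\alpha}(w_\alpha)$ converges to some $w'\in S$. By continuity of
$\psi$, $p$ and $v$, we have $C\subset Z(p(w),v(w),s)$. Since $C$ contains
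$(0,w)$ and $(s,w')$, we get $w'=h_s(w)$.
\end{proof}

By uniqueness, $h$ fixes $w$ whenever $\psi$ fixes $p(w)$.

\subsection{Components in families}

\begin{lem}\label{trivial}
Let $B$ be an integral $K$-variety and let $\xi$ be a definable map from
$\PP^k\times B$ to $\R^s_{\geq0}$. There are a dense open subset
$B^\circ\subset B$, a finite \'etale cover $B'\to B^\circ$ with $B'$ integral,
and functions $g_1,\dots,g_r\in\mathcal O(B')$ with the following property.

Let $B''$ be a good analytic space over an extension, with a morphism to
$B'^{\an}$. Let $J$ be compact and connected, and let $u\colon J\to B''$ be a
continuous map along which every $|g_i|$ is constant. Let $\Theta\subset\R^s$
be a subset such that
\[
Z=\{(j,z)\in J\times\PP^k_{B''}:\ z\text{ lies over }u(j),\ \xi(z)\in\Theta\}
\]
is compact. Then each component of $Z$ has a non-empty connected fibre over
every point of $J$.
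\end{lem}

\begin{proof}
For a form $Q$ of degree $e$, put $|Q|(z)=|Q(z)|/\max_i|z_i|^e$. Take $\sim$
from Theorem \ref{HL2}, and let $b$ be the generic point of $B$. Fix a
valuation, of any rank, on $K(B)^{\mathrm{alg}}$ extending that of $K$. By
quantifier elimination, there is a finite family $\mathbf Q$ of forms over
$K(B)^{\mathrm{alg}}$ such that
\begin{equation}\label{separate}
\forall z,z'\qquad |\mathbf Q|(z)=|\mathbf Q|(z')\ \Longrightarrow\ z\sim_bz'.
\end{equation}
This is a first order condition on $b$ and the coefficients of $\mathbf Q$. It
therefore holds on a subset of the space of valuations that is open for the
constructible topology. That space is compact, and \eqref{separate} persists
when $\mathbf Q$ is enlarged. So one family works for all the valuations.

Replacing the forms by powers, we may assume that their coefficients lie in a
finite separable extension $E$ of $K(B)$. Choose a finite \'etale cover
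$B'\to B^\circ$, with $B'$ affine and integral with function field $E$, on
which they are regular. The definable subset of $B'$ where \eqref{separate}
holds contains every point that is generic over $K$. By the compactness theorem
it contains a dense Zariski open set. Shrinking $B^\circ$, we may assume that
it is all of $B'$. By quantifier elimination again, the image of
$(|\mathbf Q|,\xi)$ on the fibre over a point of $B'$ depends only on the
absolute values of finitely many $g_i\in\mathcal O(B')$ at that point.

Now let $J$ and $Z$ be as in the statement. The compact set
$\Pi=|\mathbf Q|(Z_j)$ is independent of $j$. Two points of $Z_j$ with the same
image in $\Pi$ are joined by a path in $Z_j$, as one sees by lifting them to
$L$-points and using \eqref{separate}. Let $c$ be a component of $\Pi$. Its
preimage in $Z_j$ is a union of components of $Z_j$. A partition of that
preimage into two non-empty closed sets would thus induce such a partition of
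$c$. So the preimage is non-empty and connected. As $Z$ is compact and $J$ is
connected, the preimage of $c$ in $Z$ is connected too. These preimages are
therefore the components of $Z$.
\end{proof}

\begin{lem}\label{segment}
Let $\xi$ be a $K$-definable map from $\A^m\times\A^1\times\A^k$ to
$\R^s_{\geq0}$. There is a non-zero $R\in K[a,t]$, divisible by $t$, with the
following property. Let $F$ be an extension, $a\in F^m$ generic, $x\in\A^1_F$,
and $0<\rho_0\leq\rho_1\leq d_{R(a,\cdot)}(x)$. If $\Theta\subset\R^s$ and the
space
\[
Z=\{(\rho,w)\in[\rho_0,\rho_1]\times\A^{1+k}_F:\
w\text{ lies over }x_\rho,\ \xi(a,w)\in\Theta\}
\]
is compact, then it is rooted.
\end{lem}

\begin{proof}
Extend $\xi$ by zero from $\A^k$ to $\PP^k$, and append the indicator function
of $\A^k$. Apply Lemma \ref{trivial} with $B=\A^{m+1}$, and then Theorem
\ref{HL3} with $E=K(B')$. Let $R$ be the product of the polynomial given by
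that theorem with the numerators and denominators of the non-zero coefficients
of the characteristic polynomials of the $g_i$ over $K(a,t)$.

Let $C\to\PP^1_F$ be as in Theorem \ref{HL3}. Let $\widetilde J$ be the space
of pairs $(\rho,u)$ with $\rho\in[\rho_0,\rho_1]$ and $u\in C^{\an}$ over
$x_\rho$. Let $\widetilde Z$ be the preimage of $Z$ in
$[\rho_0,\rho_1]\times(C\times\A^k)^{\an}$. Finite flat morphisms are open
\cite[Proposition 3.2.7]{Ber93}. So $\widetilde J\to[\rho_0,\rho_1]$ and
$\widetilde Z\to Z$ are open surjections of compact spaces. Such a map sends
clopen sets to clopen sets, and hence sends each component onto a component. It
therefore suffices to show that $\widetilde Z$ is rooted.

Let $J$ be a component of $\widetilde J$. It has a point over $\rho_1$, and we
claim that it has only one. By \eqref{standard}, there is a time $r$ at which
the standard homotopy sends every $x_\rho$ with $\rho\leq\rho_1$ to
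$x_{\rho_1}$, and up to which it fixes $x_{\rho_1}$. At that time the lifted
homotopy maps $J$ continuously into the finite fibre over $x_{\rho_1}$, and
fixes this fibre pointwise. This proves the claim.

Since $\rho_0>0$, no non-zero polynomial vanishes at any $x_\rho$. So $J$ maps
into the open subset of $C$ that lies over $B^\circ$, which maps to $B'$. By
the choice of $R$, the Newton polygon of the characteristic polynomial of $g_i$
is constant along the path $x_\rho$. Thus $|g_i|$ takes finitely many values on
$J$, and is constant. By Lemma \ref{trivial}, each component of $\widetilde Z$
over $J$ has a non-empty connected fibre over the unique top point of $J$.
\end{proof}

\section{Deformations of boxes}\label{boxes}

We fix the following data.
\begin{itemize}
\item A good Hausdorff analytic space $Y$, a locally compact Hausdorff space
$\Lambda$, and a closed subset $\Omega\subset Y\times\Lambda$.
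\item Continuous maps $\mu\colon\Lambda\to\R^m_{>0}$ and
$\lambda\colon\Lambda\to\R_{>0}^N$.
\item A finite closed cover $(\Omega_\alpha)$ of $\Omega$, and morphisms
$b_\alpha$ to $\A^m$, each defined on an analytic domain of $Y$ containing the
image of $\Omega_\alpha$. We require $|b_\alpha-b_{\alpha'}|\leq\mu$,
coordinatewise, on $\Omega_\alpha\cap\Omega_{\alpha'}$.
\end{itemize}
So each point of $\Omega$ determines a box in $\A^m$. For $0\leq j\leq N$, let
$\cW_j\subset\A^j_Y\times\Lambda$ be the preimage of $\Omega$. Put $\cW=\cW_N$,
and let $p_j\colon\cW\to\cW_j$ be the projection. For a non-zero
$P\in K[b,z_1,\dots,z_j]$, define a function on $\cW_j$ by
\[
\|P\|=\max_{I,I'}\,\bigl|(\partial_b^I\partial_z^{I'}P)(b_\alpha,z)\bigr|\,
\mu^I\lambda^{I'}\qquad\text{over }\Omega_\alpha.
\]
This is the supremum of $|P|$ on the box with centre $(b_\alpha,z)$ and
polyradius $(\mu,\lambda)$. It is independent of $\alpha$, continuous and
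\emph{nowhere zero}. It is unchanged by inflation of the coordinates $z$ by
radii at most $\lambda$. We write $\iota$ for inflation by $\lambda$, and
$\|\cP\|=(\|P\|)_{P\in\cP}$ for a finite set $\cP$.

\begin{prop}\label{boxprop}
Let $\cP\subset K[b,z_1,\dots,z_N]$ be a finite set of non-zero polynomials.
There are a finite set $\cP_0\supset\cP\cup\{z_1,\dots,z_N\}$ of non-zero
polynomials and a contraction of $\cW$ along $(p_0,\|\cP_0\|)$ whose image is
fixed pointwise by $\iota$. The contraction commutes with base change in $Y$.
\end{prop}

\begin{proof}
By descending induction on $j$, we construct finite sets $\cP_j$ and
contractions of $\cW$ along $\Phi_j=(p_j,\|\cP_j\|)$, with images $S_j$. Start
with $\cP_N=\cP\cup\{z_1,\dots,z_N\}$ and $S_N=\cW$. The sets $\cP_j$ will
contain $\cP_N$, so the maps $\Phi_j\colon\cW\to\cW_j\times\R_{>0}^{\cP_j}$
will be proper.

Suppose that stage $j\geq1$ is done. Put $t=z_j$, and regard
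$(b,z_1,\dots,z_{j-1})$ as the variables $a$. Let $\xi$ list the absolute
values of the elements of $\cP_j$ and of all their divided derivatives in all
the variables. Let $R\in K[a,t]$ be given by Lemma \ref{segment}, and define a
continuous positive function on $\cW_j$ by
\[
\sigma=\min_{i\geq1,\ \partial_t^iR\neq0}
\bigl(\|R\|/\|\partial_t^iR\|\bigr)^{1/i}.
\]
Let $\psi_s\colon\cW_j\to\cW_j$ inflate the coordinate $t$ by the radius
$s\sigma$. This is a homotopy over $\cW_{j-1}$.

\smallskip\noindent\textbf{Step 1.} \emph{The homotopy $\psi$ on a fibre.}
Fix a point of $\cW_{j-1}$, with completed residue field $F$. The fibre of
$\cW_j$ over it is $\A^1_F$. Let $F'$ be the completion of $F(u)$ for the Gauss
norm of polyradius $(\mu,\lambda_1,\dots,\lambda_{j-1})$. The point
\[
a=(b_\alpha,z_1,\dots,z_{j-1})+u\in F'^{\,m+j-1}
\]
is generic. The projection $\pi\colon\A^n_{F'}\to\A^n_F$ has a continuous
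section $e$, obtained by taking the Gauss norm in $u$ over each point. It
commutes with inflations and coordinate projections. By \eqref{distance}, for
$x\in\A^1_F$,
\[
\|R\|(x)=|R(a,e(x)_{\lambda_j})|,\qquad
\sigma(x)=d_{R(a,\cdot)}(e(x)_{\lambda_j})
=\max\bigl(\lambda_j,d_{R(a,\cdot)}(e(x))\bigr).
\]
By \S\ref{inflation}, $\psi$ preserves $\sigma$ and $\|R\|$. It is thus a
deformation retraction onto the set $\Delta_j$ of points with
$x_{\sigma(x)}=x$.

If $x\in\Delta_j$, then $e(x)=e(x)_{\lambda_j}$ is an inflation of a root of
$R(a,\cdot)$. The inflations of the roots form finitely many rays, and
$|R(a,\cdot)|$ is strictly increasing along each of them. As $e$ is injective,
$\|R\|$ is finite-to-one on each fibre of $\Delta_j\to\cW_{j-1}$.

\smallskip\noindent\textbf{Step 2.} \emph{Lifting $\psi$ to $S_j$.}
To apply Lemma \ref{lifting}, we must show that
\[
Z=\{(\rho,w)\in[0,\rho_1]\times\A_F^{N-j+1}:\
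w\text{ lies over }x_\rho,\ \|\cP_j\|(w)=c\}
\]
is rooted whenever $\rho_1\leq\sigma(x)$. Put $\rho_0=\min(\rho_1,\lambda_j)$,
and let $Z^+\subset Z$ be the part where $\rho\geq\rho_0$. Let $w_\tau$ be the
inflation of $w$ by $\tau$ in the coordinate $t$. The homotopy
\[
(\rho,w)\mapsto(\max(\rho,\tau),w_\tau),\qquad 0\leq\tau\leq\rho_0,
\]
preserves $Z$ and $Z^+$, and ends in $Z^+$. So each component of $Z$ meets
$Z^+$ in a component of $Z^+$, and it suffices to treat $Z^+$. If
$\rho_0=\rho_1$ there is nothing to prove.

Otherwise $\lambda_j<\rho_1\leq\sigma(x)=d_{R(a,\cdot)}(e(x))$. Let $Z'$ be the
compact space of pairs $(\rho,w')$, with $\rho\in[\rho_0,\rho_1]$ and
$w'\in\A^{N-j+1}_{F'}$ over $e(x)_\rho$, such that $\|\cP_j\|(\pi(w'))=c$. The
box that defines these norms also has centre $(a,w')$. So the last condition
depends only on $\xi(a,w')$, and $Z'$ is rooted by Lemma \ref{segment}. The
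maps $e$ and $\pi$ exhibit $Z^+$ as a retract of $Z'$ over $[\rho_0,\rho_1]$.
Each component of $Z^+$ is therefore the image of a component of $Z'$, and
$Z^+$ is rooted.

\smallskip\noindent\textbf{Step 3.} \emph{End of the proof.}
Follow the contraction onto $S_j$ by the lift of $\psi$. The result is a
deformation retraction onto $S_{j-1}=S_j\cap p_j^{-1}(\Delta_j)$. It preserves
$\Phi_{j-1}$, where $\cP_{j-1}=\cP_j\cup\{R\}$. By Step 1, the intersection of
$S_{j-1}$ with a fibre of $\Phi_{j-1}$ lies in finitely many fibres of
$\Phi_j$. It is thus totally disconnected, and the induction is complete.

We have $S_0=\bigcap_jp_j^{-1}(\Delta_j)$. The map $\iota$ commutes with each
$p_j$ and each $\psi$, so $\iota(S_0)\subset S_0$. The path $w_{\tau\lambda}$,
$0\leq\tau\leq1$, joins $w$ to $\iota(w)$ within a fibre of $\Phi_0$. Hence
$\iota(w)=w$ for $w\in S_0$.

Finally, the polynomials $R$ do not depend on $Y$. So base change commutes with
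each $\psi$ and respects each $S_j$. It then commutes with the lifts, by the
uniqueness in Lemma \ref{lifting}.
\end{proof}

\section{Relative skeleta}\label{relative}

Until \S\ref{completing}, we assume in case (A) that the morphism is smooth.
Let $\xi_1,\dots,\xi_\ell$ be the given tame functions. In this section, the
absolute value of a tuple of coordinates of a chart is the maximum of their
absolute values.

\subsection{The initial set-up}
Let $\mathbb E$ be the affine line in case (A), and the closed unit disc in
case (B). By the Jacobian criterion, there are finitely many charts
$U_i\subset X$ and $Y_i\subset Y$, for $1\leq i\leq n$, with
$f(U_i)\subset Y_i$ and with closed immersions
\[
b_i\colon Y_i\to\mathbb E^{m_i},\qquad
(f,g_i)\colon U_i\to Y_i\times\mathbb E^{d_i+e_i},
\]
such that $U_i$ is defined by $e_i$ equations whose Jacobian matrix in the last
$e_i$ variables is invertible on $U_i$. In case (A) the charts are affine
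Zariski open sets, the $U_i$ cover $X$, and the equations are polynomials in
$(b_i,g_i)$. In case (B) the charts are strictly affinoid domains, the
topological interiors of the $U_i$ cover $X$, and the equations are restricted
power series. Let $g'_i$ denote the first $d_i$ coordinates of $g_i$.

We choose tame functions $\kappa_i\colon X\to(0,1]$, and subsets
$U_i^+\subset U_i$ closed in $X$, such that:
\begin{itemize}
\item $\kappa=\min_i\kappa_i$ is a proper map to $(0,c]$, for some $c<1$;
\item $\kappa_i=1$ outside $U_i^+$;
\item $|b_i\circ f|\leq\kappa^{-2}$ and $|g_i|\leq\kappa^{-2}$ on $U_i^+$.
\end{itemize}

In case (A), let $\delta_i=1/\max(1,|b_i\circ f|,|g_i|)$ on $U_i$, and
$\delta_i=0$ elsewhere. The sets $\{\delta_i\geq r\}$, for $r>0$, are compact.
So $\delta_i$ is continuous, and $\delta=\max_i\delta_i$ is a proper map to
$(0,1]$. For some $c<1$ in $|K^\times|$, take
$\kappa_i=\min(1,c\delta^2/\delta_i)$ and $U_i^+=\{\delta_i\geq c\delta^2\}$.
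Then $\kappa=c\delta$.

In case (B), take $U_i^+=U_i$. A point interior to $U_i$ satisfies strictly the
inequalities of some Laurent domain $\{|h_k|\leq1,\ |h'_l|\geq1\}$ contained in
that interior. For some $c'<1$ in $|K^\times|$, consider the function
$\min(1,\max_{k,l}(c',|h_k|,|h'_l|^{-1}))$, extended by $1$ outside $U_i$. It
is tame, and less than $1$ at the point. By compactness, finitely many such
functions suffice, with charts repeated if necessary.

Put $\Lambda=(0,1]^n\times\R_{>0}^\ell$, and consider the proper map
\[
\nu=(\kappa_1,\dots,\kappa_n,\xi_1,\dots,\xi_\ell)\colon X\to\Lambda.
\]
We also regard $\kappa_i$ and $\kappa$ as functions on $\Lambda$. The index $i$
is \emph{active} at a point if $\kappa_i<1$ there.

\begin{lem}\label{hensel}
There is an integer $A\geq1$ with the following property. Let $x\in U_i^+(L)$,
$y=f(x)$ and $\varepsilon=\kappa(x)$. Let $D$ be the closed polydisc of radius
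$\varepsilon^A$ about $g'_i(x)$. For each $y'\in Y_i(L)$ with
$|b_i(y')-b_i(y)|\leq\varepsilon^A$, the map $g'_i$ has an analytic section
$s_{y'}\colon D\to U_{i,y'}$, and:
\begin{enumerate}
\item $\nu=\nu(x)$ on $s_{y'}(D)$;
\item if $x\in U_k^+$, then $s_{y'}(D)\subset U_k$ and
\[
|g_k(s_{y'}(u))-g_k(x)|\leq
\varepsilon^{-A}\max\bigl(|u-g'_i(x)|,\,|b_i(y')-b_i(y)|\bigr);
\]
\item $s_y(D)$ contains every $x'\in U_{i,y}$ with
$|g_i(x')-g_i(x)|\leq\varepsilon^A$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\varepsilon\leq c<1$, constants can be absorbed into powers of
$\varepsilon$. The Taylor coefficients at $x$ of the equations of $U_i$, and
the entries of the inverse Jacobian matrix, are bounded by a fixed power of
$1/\varepsilon$. Apply the implicit function theorem, treating $b_i$ as a
parameter. For a fixed $A_1$, it expresses the last $e_i$ coordinates as
$\varepsilon^{-A_1}$-Lipschitz analytic functions of $(b_i,g'_i)$ on the
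polydisc of radius $\varepsilon^{A_1}$. Their graph contains all solutions
within distance $\varepsilon^{A_1}$ of $x$.

We may then take $A=A_1+A_2$, provided that $A_2$ satisfies the following.
\begin{quote}
If $x'\in U_i(L)$ is at distance $\eta\leq\varepsilon^{A_2}$ from $x$ in the
coordinates $(b_i\circ f,g_i)$, then $\nu(x')=\nu(x)$. If moreover
$x\in U_k^+$, then $x'\in U_k$ and
$|g_k(x')-g_k(x)|\leq\varepsilon^{-A_2}\eta$.
\end{quote}

In case (B), the sets $U_i\cap U_k$, and the domains of $U_i$ on which the
coordinates of $\nu$ are monomial, are finite unions of rational domains of
$U_i$, by the Gerritzen--Grauert theorem. A rational domain is stable under
uniformly small displacements, and its analytic functions are Lipschitz at
small distances. In particular such displacements preserve the absolute value
of a given unit. This gives $A_2$.

In case (A), first fix $\varepsilon$. The pairs $(x,x')$ with $x\in U_i^+$,
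$\kappa(x)=\varepsilon$ and distance at most $\eta$ form a compact subset of
the analytic product $U_i\times U_i$. These sets shrink into the diagonal as
$\eta\to0$. Let $\chi$ be a coordinate of $\nu$. The supremum of
$(\chi(x')/\chi(x))^{\pm1}$ on these sets tends to $1$ as $\eta\to0$. It is
piecewise monomial in $\eta$, so it equals $1$ for small $\eta$. If
$x\in U_k^+$, compactness also gives $x'\in U_k$ for small $\eta$. On
$(U_i\cap U_k)^2$, the difference $g_k(x')-g_k(x)$ is a combination of the
coordinate differences with regular coefficients. This gives a finite Lipschitz
constant.

So for each $\varepsilon$ there is $r\in(0,1]$ such that the required
assertions hold with $r$ in place of $\varepsilon^{A_2}$. The supremum of such
$r$ is a positive definable function of $\varepsilon$. It therefore exceeds a
fixed power of $\varepsilon$.
\end{proof}

Fix $M=2A+4$. To the coordinates of $g_i$ and of $b_i$ we assign the respective
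radii
\[
\lambda_i=\kappa_i^{M}\kappa^{-2},\qquad \mu_i=\kappa_i^{2M}\kappa^{-2}.
\]
Together they form maps $\lambda\colon\Lambda\to\R^N_{>0}$ and
$\mu\colon\Lambda\to\R_{>0}^m$, where $N=\sum(d_i+e_i)$ and $m=\sum m_i$. For
$\alpha\subset\{1,\dots,n\}$, let $X_\alpha$ be the set of
$x\in\bigcap_{i\in\alpha}U_i^+$ at which every active index lies in $\alpha$.
The $X_\alpha$ form a closed cover of $X$.

\subsection{The inflation homotopy}
For $x\in X(L)$ and $\tau\geq 0$, consider the following subset of the fibre of
$f$ over the $L$-point $f(x)$:
\[
B(x,\tau)=\{x':\ \nu(x')=\nu(x),\ \ |g_k(x')-g_k(x)|\leq\tau\lambda_k
\text{ for all active }k\}.
\]

\begin{lem}\label{balls}
For $0<\tau\leq1/\kappa(x)$, the set $B(x,\tau)$ is an analytic domain
isomorphic to a closed polydisc. Sending a point of $X$ to the image of the
Gauss point of $B(x,\tau)$, for an $L$-point $x$ above it, defines a
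deformation retraction $(I_\tau)_{0\leq\tau\leq1}$ of $X$ that preserves $f$
and $\nu$.
\end{lem}

\begin{proof}
Let $x\in X_\alpha$, and choose $i\in\alpha$ with
$\kappa_i(x)=\kappa(x)=\varepsilon$. Then $\lambda_i\leq\lambda_k$ for all $k$,
and $\tau\lambda_i\leq\varepsilon^{M-3}<\varepsilon^{2A}$. By Lemma
\ref{hensel}, $B(x,\tau)$ is the subset of $s_{f(x)}(D)$ where
$|g_k-g_k(x)|\leq\tau\lambda_k$ for all $k\in\alpha$. Indeed, the inequalities
for inactive $k\in\alpha$ follow from the one for $i$, by part (2) of that
lemma.

Use the coordinates $u=g'_i-g'_i(x)$ on $D$. Let $g$ be a coordinate of some
$g_k$ with $k\in\alpha$, and write $\lambda_g=\lambda_k$. The power series
$g-g(x)$ is bounded by $1$ on $D$. Let $l_g$ be its linear part. On the
polydisc $|u|\leq\tau\lambda_i$, its higher terms have norm at most
\[
\varepsilon^{-2A}(\tau\lambda_i)^2<\tau\lambda_i\leq\tau\lambda_g.
\]
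The coordinates $u$ occur among the $l_g$. Hence $B(x,\tau)$ is defined by the
inequalities $|l_g(u)|\leq\tau\lambda_g$.

Choose a set $\gamma$ of $d_i$ of the coordinates $g$ that maximizes
$|\det(l_g)_{g\in\gamma}|/\prod_{g\in\gamma}\lambda_g$. By Cramer's rule, the
inequalities with $g\in\gamma$ imply the others. So $B(x,\tau)$ is the polydisc
of polyradius $\tau\lambda_\gamma$ in the coordinates $(l_g)_{g\in\gamma}$. By
the strict estimate on the higher terms, the same is true in the coordinates
$(g-g(x))_{g\in\gamma}$. Its Gauss point is its Shilov boundary, so it does not
depend on the choices. It is compatible with extension of $L$. Thus $I_\tau$ is
well defined, and we put $I_0=\mathrm{id}$.

The points at which a given triple $(\alpha,i,\gamma)$ may be used form a
closed subset of $X$. These finitely many subsets cover $X$. On one of them,
for a function $h$ on $U_i$, we have
\[
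|h(I_\tau(x))|=\max_I|\partial^I_\gamma h(x)|\,(\tau\lambda_\gamma)^I,
\]
where the $\partial_\gamma^I$ are the divided derivatives over $Y$ in the
coordinates $\gamma$. Each term is continuous in $(\tau,x)$. Since $h$ is
locally uniformly bounded on the larger polydisc $B(x,1/\kappa(x))$, the terms
tend to $0$ locally uniformly for $\tau\leq1$. So $I$ is continuous.

Finally, let $x'$ be a point, rational over a larger field, above the Gauss
point of $B(x,1)$. For $\tau\leq1$ we have $B(x',\tau)\subset B(x,1)$. Every
function on $B(x,1)$ is at least as large at the Gauss point of $B(x',\tau)$ as
at $x'$. Hence $I_\tau\circ I_1=I_1$.
\end{proof}

\subsection{Embedding in a space of boxes}
Let $\Omega$ and $\Omega_\alpha$ be the images of $X$ and $X_\alpha$ under the
proper map $(f,\nu)$. Let $b_\alpha$ be the tuple whose $i$-th block is $b_i$
for $i\in\alpha$, and $0$ otherwise. Define $g_\alpha$ similarly. If
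$\kappa_i=1$, then $\lambda_i=\mu_i=\kappa^{-2}$. On $U_i^+$, the boxes with
these radii about $g_i$ and $b_i\circ f$ are the boxes about $0$. We are
therefore in the situation of \S\ref{boxes}, and the formula
\[
\beta(x)=\bigl((f,g_\alpha)(x)_{\lambda},\ \nu(x)\bigr)
\qquad(x\in X_\alpha)
\]
defines a continuous proper map $\beta\colon X\to\cW$. We write $g(x)$ and
$b(y,\nu)$ for $g_\alpha(x)$ and $b_\alpha(y)$ when $\alpha$ is the set of
active indices.

Let $X^\flat=I_1(X)$, and let $T=\iota^{-1}(\beta(X))$, a closed subset of
$\cW$. Two boxes of equal polyradius that meet are equal. Consequently $T$
consists of the images of the $L$-points $(y,z,\nu)$ for which there is
$x\in X(L)$ with $f(x)=y$, $\nu(x)=\nu$ and $|z-g(x)|\leq\lambda$
coordinatewise.

\begin{lem}\label{embedding}
We have $\beta\circ I_\tau=\beta$, and $\beta$ restricts to a homeomorphism
$X^\flat\to\beta(X)$.
\end{lem}

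\begin{proof}
All points of $B(x,1)$ have the same value of $\nu$ and the same box. This
gives the first assertion. Suppose that $\beta(x)=\beta(x')$. Lift $x$ and $x'$
to $L$-points, over the same $L$-point of $Y$, whose boxes have a point in
common. Then $B(x,1)=B(x',1)$, so $I_1(x)=I_1(x')$. Thus $X^\flat\to\beta(X)$
is a proper continuous bijection.
\end{proof}

\begin{lem}\label{definable}
There is a finite set $\cP\subset K[b,z]$ of non-zero polynomials such that $T$
is a union of fibres of $(p_0,\|\cP\|)$. For each $y\in Y$, the set
$T_y\subset\A^N_{\mathcal H(y)}\times\Lambda$ is definable over
$\mathcal H(y)$.
\end{lem}

\begin{proof}
Let $\cT(L)$ be the set of $(b,z,\nu)\in L^{m+N}\times\Lambda$ for which there
is $x\in X(L)$ with
\[
\nu(x)=\nu,\qquad|b-b(f(x),\nu)|\leq\mu,\qquad|z-g(x)|\leq\lambda,
\]
the inequalities being coordinatewise. We claim that $\cT$ is $K$-definable.
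This is clear in case (A).

In case (B), replace $\nu$ by the tuple of absolute values of a point of
$\Gm^{n+\ell}$. For $x\in X_\alpha$, the three conditions then define a compact
strictly analytic domain in $X\times\A^{m+N}\times\Gm^{n+\ell}$. Its projection
to $\A^{m+N}\times\Gm^{n+\ell}$ is flat. By Raynaud's theorem, the image of a
compact strictly analytic space under a flat morphism is a compact strictly
analytic domain (\cite[Corollary 5.11]{BL}, \cite[Theorem 9.2.1]{Duc}). The
image is thus a finite union of rational domains of a polydisc, and these can
be defined by polynomials. Each $L$-point of the image lifts to an $L$-point,
because its fibre is a non-empty strictly $L$-analytic space. The claim
follows.

Next, we show that an $L$-point $(y,z,\nu)$ maps to $T$ if and only if
\begin{equation}\label{test}
y\in Y_i\text{ for all active }i,\quad\text{and}\quad
(b(y,\nu),z,\nu)\in\cT.
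\end{equation}
Necessity is clear. Conversely, let $x$ witness the second condition, and
choose $i$ with $\kappa_i(x)=\kappa(x)=\varepsilon$. Then
$|b_i(y)-b_i(f(x))|\leq\varepsilon^{2M-2}$. By Lemma \ref{hensel}, the point
$x'=s_y(g'_i(x))$ lies over $y$ and satisfies $\nu(x')=\nu$. For active $k$ it
also satisfies
\[
|g_k(x')-g_k(x)|\leq\varepsilon^{2M-2-A}\leq\varepsilon^{M-2}\leq\lambda_k .
\]
So $|z-g(x')|\leq\lambda$, as required. In particular $T_y$ is definable.

By quantifier elimination, membership in $\cT$ depends only on $\nu$ and the
values $|P(b,z)|$, for $P$ in a finite set $\cP$ of non-zero polynomials. It is
unchanged when $(b,z)$ is replaced by a generic point of its box, and there
$|P|$ takes the value $\|P\|$. The first condition in \eqref{test} holds on all
of $\cW$. This proves the lemma.
\end{proof}

\subsection{Completing the proof of Theorem \ref{main}}\label{completing}

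\subsubsection*{The smooth case}
Apply Proposition \ref{boxprop} to the set $\cP$ of Lemma \ref{definable}. We
obtain a contraction $G_t$ of $\cW$ along $(p_0,\|\cP_0\|)$, with image $S_0$.
It preserves $T$. Define the continuous map
\[
q=(\beta|_{X^\flat})^{-1}\circ\iota\colon T\to X^\flat.
\]
It satisfies $q\circ\beta=I_1$ and $\beta\circ q=\iota$. Let $H$ be the
homotopy $I$ followed by the homotopy $q\circ G_t\circ\beta$. It preserves $f$
and the proper map
\[
v=(\nu,\|\cP_0\|\circ\beta)\colon X\to\R^k_{>0},
\]
and it ends in $S=q(S_0\cap T)$.

Since $\iota$ fixes $S_0$ pointwise, $\beta$ maps $S$ homeomorphically onto
$S_0\cap T$, with inverse $q$. So both parts of $H$ fix $S$ pointwise, and $H$
is a contraction along $(f,v)$ with image $S$. Each $S_y$ is homeomorphic to
the image of a contraction of $T_y$ along the proper definable map
$(\nu,\|\cP_0\|)$. It is polyhedral by Lemmas \ref{definable} and
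\ref{polyhedral}.

For a base change $Y'\to Y$, we pull back the charts and the functions, and
keep the same $M$ and the same polynomials. The estimates of Lemma \ref{hensel}
and the criterion \eqref{test} concern only $L$-points of $X$ and $Y$. So the
construction applies unchanged, and gives a contraction of $X\times_YY'$ along
the pullback of $(f,v)$. The maps $I$, $\beta$, $\iota$ and $G$ commute with
base change, and hence so does $H$. This settles case (B), and case (A) for
smooth morphisms.

\subsubsection*{Isolated singularities}
In case (A), let $\Sigma\subset X$ be the non-smooth locus. Choose a proper
tame function $\delta\colon X\to(0,1]$, using affine charts as above. Using
homogeneous equations, choose a continuous definable function
$d\colon X\to[0,1]$ with zero locus $\Sigma$. Apply the smooth case to
$X\smallsetminus\Sigma$, with $d$ and $\delta$ among the functions to be
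preserved. Extend $H$ by the identity on $\Sigma$.

Let $x_\alpha$ be a net converging to $x\in\Sigma$. The tracks
$H([0,1]\times\{x_\alpha\})$ are compact and connected. They eventually lie in
a fixed compact set, because $(f,\delta)$ is proper and preserved. The limit of
any convergent subnet of tracks is connected, contains $x$, and lies in
$f^{-1}(f(x))\cap\{d=0\}$. This last set is finite, so the limit is $\{x\}$.
Hence $H$ is continuous. The same argument applies after base change.

The supremum of the coordinates of $v$ on the compact set $\{d\delta=r\}$, for
$r>0$, is a definable function of $r$. So for a large integer $a$, the map
$d^av$ extends continuously by zero to $\Sigma$. Replace $v$ by
\begin{equation}\label{v}
(\delta,d,d^av)\colon X\to(0,1]\times\R^{k+1}_{\geq0}.
\end{equation}
The new $v$ is continuous, proper and definable. On $X\smallsetminus\Sigma$ it
has the same fibres as the old one. Thus $H$ is a contraction of $X$ along
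$(f,v)$, and remains one after base change. Lemma \ref{polyhedral}, applied to
the fibres of $f$, shows that its image is a relative skeleton. This proves
Theorem \ref{main}. \qed

\section{Compatible deformations}

\begin{proof}[Proof of Theorem \ref{compatible}]
Put $X=V'^{\an}$, $Y=V^{\an}$ and $f=\phi^{\an}$. Let $v$ be the map \eqref{v},
and let $H^{\mathrm{rel}}$ be the contraction along $(f,v)$ constructed above,
with image $S$. Embed $V'$ in $\PP^k\times V$ over $V$. Let $\xi$ consist of
the indicator function of $V'$ and the extension of $v$ by zero.

\smallskip\noindent\textbf{Step 1.} \emph{A finite cover of the base.}
By Lemma \ref{trivial} and noetherian induction, $V$ is a finite disjoint union
of integral locally closed subvarieties $B_\alpha$, each with a cover
$B'_\alpha\to B_\alpha$ and functions $g_{\alpha,i}$ as in that lemma. By
shrinking at each step, we may assume that $B'_\alpha$ is obtained by adjoining
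a root of a polynomial
\[
T^e+(s_1/s_0)T^{e-1}+\dots+s_e/s_0^e .
\]
Here $s_0\in H^0(V,\mathcal L)$ is nowhere zero on $B_\alpha$ and
$s_j\in H^0(V,\mathcal L^{j})$ for $j\geq1$, for some ample line bundle
$\mathcal L$ on $V$.

Let $\widetilde V_\alpha\subset\mathcal L^{\oplus e}$ be the scheme of ordered
systems of roots of $T^e+s_1T^{e-1}+\dots+s_e$. Let $\widetilde V$ be the
reduced fibre product of the $\widetilde V_\alpha$ over $V$. It is finite and
surjective over $V$. A product $G$ of symmetric groups acts on it over $V$,
transitively on geometric fibres. The preimage $\widetilde B_\alpha$ of
$B_\alpha$ maps to $B'_\alpha$. Put $\widetilde Y=\widetilde V^{\an}$ and
$\widetilde X=X\times_Y\widetilde Y$. Then $Y=\widetilde Y/G$ and
$X=\widetilde X/G$ as topological spaces.

Let $\widetilde S\subset\widetilde X$ be the image of the contraction obtained
by base change. As the contractions commute with base change, $\widetilde S$ is
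$G$-stable and $S=\widetilde S/G$.

\smallskip\noindent\textbf{Step 2.} \emph{Lifting a deformation of the base.}
Choose a proper tame function $\delta_Y\colon Y\to(0,1]$. By Theorem \ref{HL1},
there is a $G$-equivariant deformation retraction $\widetilde\psi$ of
$\widetilde Y$ that preserves $\delta_Y$, the sets $\widetilde B_\alpha^{\an}$,
and the functions $|g_{\alpha,i}|$ on them. Apply Lemma \ref{trivial} to its
tracks, with $J=[0,s]$. This verifies the hypothesis of Lemma \ref{lifting} for
$\widetilde X\to\widetilde Y$ and $v$. So $\widetilde\psi$ lifts to a homotopy
of $\widetilde S$ that preserves $v$. By uniqueness, the lift is
$G$-equivariant.

Passing to quotients, we obtain a deformation retraction $\psi$ of $Y$ onto a
subset $\Upsilon$. We also obtain a lift $h$ of $\psi$ to $S$, which is a
deformation retraction onto $\Upsilon'=S\cap f^{-1}(\Upsilon)$. Set
\[
(H'_t,H_t)=\begin{cases}
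(H^{\mathrm{rel}}_{2t},\ \mathrm{id})&\text{if }t\leq 1/2,\\
(h_{2t-1}\circ H_1^{\mathrm{rel}},\ \psi_{2t-1})&\text{if }t\geq1/2.
\end{cases}
\]
These are compatible deformation retractions onto $\Upsilon'$ and $\Upsilon$.

\smallskip\noindent\textbf{Step 3.} \emph{The images.}
Let $\tau$ be the map attached to $\widetilde\psi$ by Theorem \ref{HL1}. List
all the coordinates of all the maps $\tau\circ g$, for $g\in G$, in increasing
order. The result is $G$-invariant, so it descends to a continuous definable
map $\theta$ on $Y$. This map is preserved by $\psi$ and is finite-to-one on
$\Upsilon$. Hence $H$ is a contraction along $(\theta,\delta_Y)$, and $H'$ is a
contraction along $(\theta\circ f,v)$. Both maps are proper and definable. By
Lemma \ref{polyhedral}, $\Upsilon$ and $\Upsilon'$ are polyhedral. They are
closed, and hence compact if $V$ and $V'$ are projective.
\end{proof}

\begin{rem}\label{noncompact}
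One cannot require compact images in general, even for an \'etale surjection.
Let $V\subset\A^2$ be the union of the two axes, and let
$V'=V\sqcup(V\smallsetminus\{0\})$. If $H'$ and $H$ are compatible, then $H$
preserves each punctured axis. By continuity it preserves each axis, and so it
fixes $0$. The set $H_1(V^{\an}\smallsetminus\{0\})$ then accumulates at $0$
without containing it. So the image of $H'$ is not compact.
\end{rem}

\section{When the singularities are not isolated}

Let $\phi\colon V'\to V=\PP^9$ be the universal plane cubic. It is a flat
surjective morphism of smooth projective varieties, of relative dimension one.
Theorem \ref{main} applies over the open set of reduced cubics.

\begin{prop}\label{cubic}
The morphism $\phi^{\an}$ has no relative skeleton.
\end{prop}

\begin{proof}
Suppose that $S$ is one. Fix a line in $\PP^2$ and a $K$-point $p$ on it.
Choose coordinates in which the line is $x=0$ and $p=(0:0:1)$. For
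$e\in K^\times$, the equation
\[
x^3+e(y^3+xyz)=0
\]
defines an irreducible cubic $C_e$ with a node at $p$. The space $C_e^{\an}$ is
the Berkovich projective line with two points identified, so it is not
contractible. The complement of $p$ in it is $\Gm^{\an}$, which is
contractible. Hence every deformation retract of $C_e^{\an}$ contains $p$, and
$(C_e,p)\in S$.

Let $e$ tend to $0$. Since $S$ is closed, its fibre over the triple line
contains $p$. This holds for every $K$-point $p$ of the line, and these points
are dense. So that fibre of $S$ is the whole Berkovich projective line. It is
not polyhedral, because removing the Gauss point leaves infinitely many
connected components.
\end{proof}

\end{document}
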